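\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\p}{\partial}
\newcommand{\D}{\mathbf D}
\newcommand{\R}{\mathbb R}
\newcommand{\bb}{\mathbf b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Emission and observation at a single point]{Determining a Lorentzian manifold from non-linear waves emitted and observed at a single point}
\author{Claude}
\date{Autonomous unpublished manuscript}
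\subjclass[2020]{35R30, 35L71, 53C50}
\keywords{inverse problems, point source, non-linear wave equation, rectification, Lorentzian geometry}

\begin{document}

\begin{abstract}
We study a semilinear wave equation whose source and measurement are both confined to one timelike curve. We show that the resulting map between functions of one variable determines the Lorentzian metric, up to isometry, and a potential in the whole causal diamond. The metric may be any globally hyperbolic one, provided that the motion of the observer is nowhere planar. For planar motion the statement is false. The proof uses rectification of high frequency waves in place of the interaction of singularities.
\end{abstract}

\maketitle

\section{Introduction}

Kurylev, Lassas and Uhlmann \cite{KLU} discovered that a non-linear term in a wave equation makes it possible to recover a Lorentzian geometry with arbitrary dependence on time. Their method has been carried over to many equations and types of data, see for example \cite{CLOP,CLZ,FLO,HUZ,KLOU,LUW}. The question behind these works is whether an observer can learn the structure of spacetime by sending signals and listening to the echo. In \cite{KLU} the observer is modelled by an open tube around a timelike curve, with a source and a detector at every point of the tube. Tzou \cite{Tz} reduced the set of detectors to the curve itself for ultrastatic metrics. Nursultanov, Oksanen and Tzou \cite{NOT} did so for general metrics and recovered the conformal class. As they point out, their sources must still fill an open tube.

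In this work we remove the tube altogether. The observer carries one point antenna, which emits a scalar signal and afterwards records a scalar signal. The observer can neither aim the outgoing wave nor tell from which direction the echo arrives. We show that such data determine the metric itself.

We now formulate the problem. Let $(M,g)$ be a smooth globally hyperbolic manifold of signature $(-,+,+,+)$ and let $q\in C^\infty(M;\R)$. Let $\mu:[s^-,s^+]\to M$ be a smooth future pointing timelike curve parametrized by proper time, and set
$$\D:=I^+(\mu(s^-))\cap I^-(\mu(s^+)).$$
For a signal $f\in C_c^\infty((s^-,s^+))$, we denote by $f\delta_\mu$ the distribution $\varphi\mapsto\int f(s)\varphi(\mu(s))\,ds$. We consider
\begin{equation}\label{wave}
\begin{cases}
\Box_g u+qu+u^2=f\delta_\mu & \text{in }\D,\\
u=0 & \text{outside } J^+(\mu(\supp f)),
\end{cases}
\end{equation}
where $\Box_g=\operatorname{div}_g\operatorname{grad}_g$. The non-linearity is quadratic, as in \cite{KLU}, whereas that of \cite{NOT,Tz} is cubic. The point source dictates this choice: its field grows like the inverse distance to $\mu$, so the cube of the field is not locally integrable. For small $f$ there is a unique small solution $u_f\in L^{8/3}(\D)$, and it is continuous away from $\mu(\supp f)$, see Lemma \ref{forward}. The data are given by the map
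$$(Lf)(s):=u_f(\mu(s)),\qquad \max\supp f<s<s^+.$$
They depend only on the geometry and the potential in $\D$.

We say that $\mu$ is \emph{twisted} if the four vectors
\begin{equation}\label{twist}
\dot\mu,\quad \nabla_s\dot\mu,\quad \nabla_s^2\dot\mu,\quad \nabla_s^3\dot\mu
\end{equation}
are linearly independent for a dense set of $s$. In Minkowski space this means that no arc of $\mu$ lies in a hyperplane. Independence at a given point does not depend on the parametrization, and it is an open and dense condition on the curve. Hence, in every spacetime, a generic timelike curve is twisted. Our main result is as follows.

\begin{theorem}\label{main}
Let $(M_j,g_j,q_j,\mu_j)$, $j=1,2$, be as above, and suppose that both curves are twisted. If $L_1f=L_2f$ for all small $f$, then there is an isometry $\Psi:(\D_1,g_1)\to(\D_2,g_2)$ such that $\Psi\circ\mu_1=\mu_2$ and $q_1=\Psi^*q_2$.
\end{theorem}

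There is no restriction on topology, curvature or conjugate points, and the metric is not assumed to be known near the curve.

For a freely falling observer, curvature can play the role of acceleration. If $\mu$ is a geodesic, we identify the unit spheres of the spaces $\dot\mu(s)^\perp$ with $S^2$ by parallel transport and set
$$\mathcal R(s,\theta):=g(R(\theta,\dot\mu)\dot\mu,\theta)+\tfrac18\Ric(\dot\mu+\theta,\dot\mu+\theta),\qquad\theta\in S^2.$$
Our sign convention is that the Jacobi equation reads $Y''+R(Y,\dot\gamma)\dot\gamma=0$.

\begin{theorem}\label{freefall}
Theorem \ref{main} remains true if each $\mu_j$, instead of being twisted, is a geodesic such that, for a dense set of $s$, the functions $\p_s^k\mathcal R(s,\cdot)$, $k\ge0$, span the polynomials of degree at most two on $S^2$.
\end{theorem}

This condition holds for generic metrics, see Section \ref{sec_asym}. Some hypothesis of this kind is necessary, and the last vector in \eqref{twist} cannot be left out.

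\begin{proposition}\label{counter}
Let $q=0$.
\begin{enumerate}
\item If $\mu$ lies in a two-dimensional plane of Minkowski space, then there are metrics that are not flat in $\D$ and have the same map $L$ as the Minkowski metric.
\item There are two flat spacetimes, with curves along which the first three vectors in \eqref{twist} are everywhere independent, such that $L_1=L_2$ but $\D_1$ and $\D_2$ are not homeomorphic.
\end{enumerate}
\end{proposition}

Let us outline the proof. The method of \cite{KLU,NOT} needs three or four waves that cross transversally. It is not available here, since up to the cut locus all wave fronts emitted from $\mu$ are nested light cones, and these never cross. We use instead the fact that the square of a rapidly oscillating wave has a non-zero mean. The signal $F(s)\cos\omega s$ produces, up to a constant factor, a wave $AF\cos\omega s$, where $s$ now denotes the time of emission and $A$ is the geometric optics amplitude. As $\omega\to\infty$, this wave tends weakly to zero but leaves behind the source $A^2F^2/2$, which is spread out in spacetime. The data determine the response to this \emph{virtual source}. It can therefore be modulated at high frequency in its turn, and the procedure can be repeated.

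Iteration first gives all virtual sources of the form $A^2w(s,r)$, where $r$ is a certain radial coordinate along the light rays. Oscillations with non-characteristic phases then allow $w$ to depend on the inner products of the differentials of functions already obtained. The first new function is $1+2r\,a\cdot\theta+O(r^2)$, where $a$ is the acceleration and $\theta$ is the direction of the ray. Later ones contain $\dot a\cdot\theta$ and $\ddot a\cdot\theta$. For a twisted curve they separate directions, so virtual sources can be concentrated at points. This yields an isometry near the observer that identifies the solutions of the two equations. Its domain then serves as a new set of detectors, and we continue the isometry to the past along light rays. Each step involves only rays close to those that arrive first, and this keeps the high frequency analysis away from caustics.

Enlarging a space of controls by oscillation and averaging is the saturation technique of geometric control theory, which Agrachev and Sarychev \cite{AS} applied to the Navier--Stokes equations. The mean field created by an oscillating wave is known as rectification. See \cite{Bu} for this effect in general relativity and \cite{SS} for its appearance in an inverse problem. Identifying points by the values of solutions, and continuing a local isometry, are ideas from the Calder\'on problem \cite{LLS,LU}. Measurements at a single point for semilinear elliptic equations were studied in \cite{ST}.

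For the linear wave equation, uniqueness of time-dependent metrics has recently been proved from Cauchy data on a surrounding boundary when one of the metrics is close to Minkowski \cite{ORS}. In our setting the non-linearity is indispensable. By Huygens' principle, the linear analogue of $L$ vanishes for every curve in Minkowski space, and also for every short curve in a plane wave spacetime \cite{Gu}.

\section{Notation}

We write $x\le y$ if $y\in J^+(x)$ and $x\ll y$ if $y\in I^+(x)$. By global hyperbolicity, the relation $\le$ is closed, the sets $J^+(x)\cap J^-(y)$ are compact, inextendible causal curves leave every compact set, and every point has arbitrarily small causally convex neighbourhoods. We will often use the following fact \cite[Theorem 10.51]{ON}.

\begin{itemize}
\item[(C)] If $y\in J^+(x)\setminus I^+(x)$, then every causal curve from $x$ to $y$ is, up to parametrization, a lightlike geodesic with no point conjugate to $x$ before $y$.
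\end{itemize}

The \emph{retarded time} $\phi:\D\to(s^-,s^+)$ is
$$\phi(x):=\max\{s:\mu(s)\le x\}=\sup\{s:\mu(s)\ll x\}.$$
The two expressions show that $\phi$ is continuous. It is non-decreasing along future pointing causal curves and strictly increasing along timelike ones. In particular, the preimage of a dense set is dense. By (C), $\phi$ is strictly decreasing along any past inextendible lightlike geodesic in $\D$ that does not meet $\mu$.

Let $P:=\Box_g+q$. Its retarded and advanced inverses are denoted by $G$ and $G^*$. They are transposes of each other, and $\supp Gh\subset J^+(\supp h)$, see \cite{BGP}. Integrals over $M$ are taken with respect to the volume of $g$. We need two standard results.

\begin{itemize}
\item[(W)] The wave front set of $G\delta_y$ consists of $T_y^*M\setminus0$ and of the non-zero covectors whose duals are tangent to a future pointing lightlike geodesic issued from $y$, see \cite[Section 6.5]{DH}. The same holds for $G^*$ with time reversed.
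\item[(S)] The operator $G:L^{4/3}(\D)\to L^4(\D)$ is bounded, and $G:L^{4/3}(\D)\to L^2(\D)$ is compact.
\end{itemize}

The first part of (S) is the local Strichartz estimate for smooth coefficients \cite{MSS,Ta}. It follows from the $L^4$ bound for free waves with data in $H^{1/2}\times H^{-1/2}$, its dual, and the Christ--Kiselev lemma \cite{CK}. For the second part, $L^{4/3}\subset H^{-3/4}$ on three-dimensional time slices. The energy estimate therefore bounds $Gh$ in $C_tH_x^{1/4}\cap C^1_tH_x^{-3/4}$, which is locally compactly embedded in $L^2$.

\section{On the regularity of waves from a point source}

For a real or complex signal $f$ we define
\begin{equation}\label{Uk}
U_1(f):=G(f\delta_\mu),\qquad U_k(f):=-\sum_{i=1}^{k-1}G\big(U_i(f)U_{k-i}(f)\big),\quad k\ge2.
\end{equation}
Near $\mu$ we use coordinates $(t,x')\in\R^{1+3}$ in which $t$ is a Cauchy temporal function and $\mu=\{x'=0\}$.

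\begin{lemma}\label{forward}
Each $U_k(f)$ is smooth away from $\mu(\supp f)$ and is bounded by $C_k|x'|^{-1}$ near $\mu$. If $f$ is small in $C^n$, where $n$ is large enough, then $u_f=\sum_kU_k(f)$ is the unique small solution of \eqref{wave} in $L^{8/3}(\D)$, and the sum over $k\ge3$ converges uniformly on $\D$.
\end{lemma}

\begin{proof}
Let $\cI^m$ be the space of distributions that are smooth off $\mu$ and have the form $\int e^{ix'\cdot\xi}\sigma(t,\xi)\,d\xi$ near $\mu$, where $\sigma$ is a symbol of order $m$. For $m=-1,-2$ it consists of the functions that are smooth off $\mu$ and satisfy $|\p_t^i\p_{x'}^\nu u|\le C_{i\nu}|x'|^{-3-m-|\nu|}$, see \cite[Section VI.4]{St}. Thus $\cI^{-2}\cdot\cI^{-2}\subset\cI^{-1}$.

Since $\mu$ is timelike, $P$ is elliptic on its conormal bundle. For $h\in\cI^m$ with past compact support, a microlocal parametrix solves $Pu=h$ modulo a smooth function. Hence $Gh\in\cI^{m-2}$, with the same singular support as $h$. We have $f\delta_\mu\in\cI^0$, so $U_1\in\cI^{-2}$ and $U_k\in\cI^{-3}$ for $k\ge2$. This proves the first claim.

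We have $U_1\in L^{8/3}(\D)$, and $(u,u')\mapsto G(uu')$ is bounded on $L^{8/3}(\D)$ by (S). The contraction principle applied to $u=U_1-G(u^2)$ gives the solution and its expansion.

For the last claim, fix a time slab containing $\D$ and a timelike vector field $T$ tangent to $\mu$. Let $\|u\|_m$ be the sum of the $L_t^\infty L_x^2$ norms, on the slab, of the derivatives of $u$ of order at most $m$. For $h$ supported in $J^+(\mu(s^-))$,
$$\|Gh\|_2\le C(\|h\|_0+\|Th\|_0).$$
This follows from the energy estimates for $Gh$ and $TGh$ and Gr\"onwall's inequality, because $P$ is elliptic on the time slices modulo terms that contain $T$. Put $n_1=\|f\|_{C^n}$ and $n_k=\|U_k\|_1+\|TU_k\|_1$ for $k\ge2$. The first part of the proof gives $|U_1|+|TU_1|\le Cn_1|x'|^{-1}$ near $\mu$, and $n_2\le Cn_1^2$. By the Hardy and Sobolev inequalities,
$$n_k\le C\|U_k\|_2\le C'\sum_{i=1}^{k-1}n_in_{k-i},\qquad k\ge3.$$
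It follows that $\|U_k\|_{L^\infty}\le C\|U_k\|_2\le(C''n_1)^k$ for $k\ge3$.
\end{proof}

Replacing $f$ by $\epsilon f$ and expanding in $\epsilon$, we see that $L_1=L_2$ implies
\begin{equation}\label{data}
U_k(f)(\mu_1(s))=U_k(f)(\mu_2(s)),\qquad k\ge1,\quad\max\supp f<s<s^+,
\end{equation}
where the two sides are computed in $M_1$ and $M_2$. Both sides are polynomials in $f$, so \eqref{data} holds for all complex signals.

\section{Flowout from the observer}

\subsection{Retarded coordinates}
We use the retarded coordinates of general relativity \cite{PPV}, with a modified radial variable. Let $e_1,e_2,e_3$ be a Fermi--Walker orthonormal frame of $\dot\mu^\perp$, so that
$$\nabla_s\dot\mu=\sum_ia_i(s)e_i,\qquad\nabla_se_i=a_i(s)\dot\mu.$$
We identify $\dot\mu^\perp$ with $\R^3$ by this frame. For $\theta\in S^2$, set
$$\ell:=\dot\mu+\theta,\qquad\alpha:=a(s)\cdot\theta,\qquad\pi(s,\theta,\lambda):=\exp_{\mu(s)}(\lambda\ell).$$
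Let $\Lambda\subset(s^-,s^+)\times S^2\times(0,\infty)$ be the set where $\pi$ is defined and takes values in $\D$. The curves with $s$ and $\theta$ fixed are called \emph{rays}. The inner product of $d\pi(\p_\lambda)$ with each of the Jacobi fields $d\pi(\p_s)$, $d\pi(\p_\theta)$, $d\pi(\p_\lambda)$ is constant along a ray. Hence
\begin{equation}\label{gauss}
(\pi^*g)(\p_\lambda,\cdot)=-ds.
\end{equation}
In particular $\ker d\pi\subset\ker ds$, and the critical points of $\pi$ are the conjugate points of $\mu(s)$ along the rays. Let $\Lambda^0$ be the part of $\Lambda$ that precedes the first conjugate point on each ray. On $\Lambda^0$ we write $g$ and $P$ also for their pullbacks. Define $A>0$ by writing the volume as $A^{-2}ds\,d\theta\,d\lambda$. By \eqref{gauss}, $A^{-2}d\theta$ is the area element of any section of a light cone $\{s=\mathrm{const}\}$.

In this section $O(\lambda^k)$ denotes $\lambda^k$ times a function that is smooth up to $\lambda=0$, and $\nabla$ applied to a function is the gradient on $S^2$. We have $\nabla_s\ell=\alpha\ell+\nabla\alpha$. In a frame parallel along the ray, the Jacobi equation gives
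$$d\pi(\p_s)=\dot\mu+\lambda(\alpha\ell+\nabla\alpha)+O(\lambda^2),\qquad d\pi(\vartheta)=\lambda\vartheta+O(\lambda^3),\quad\vartheta\in T_\theta S^2.$$
Let $V=\p_s-\lambda\alpha\p_\lambda-\nabla\alpha$, and let $\vartheta_1,\vartheta_2$ be a local orthonormal frame on $S^2$. Then $d\pi$ maps the frame $(V,\p_\lambda,\vartheta_1/\lambda,\vartheta_2/\lambda)$ to $(\dot\mu,\ell,\vartheta_1,\vartheta_2)+O(\lambda^2)$. Therefore
\begin{equation}\label{cometric}
g(db,dc)=\p_\lambda b\,\p_\lambda c-\p_\lambda b\,Vc-Vb\,\p_\lambda c+\lambda^{-2}\nabla b\cdot\nabla c+\lambda^2E(\mathcal Db,\mathcal Dc),
\end{equation}
where $\mathcal D=(\p_s,\p_\lambda,\lambda^{-1}\nabla)$ and the bilinear form $E$ is smooth up to $\lambda=0$. Moreover, $A=\lambda^{-1}+O(\lambda)$. We define
$$r:=\lambda\exp\int_0^\lambda\Big(A(s,\theta,\lambda')-\frac1{\lambda'}\Big)d\lambda'=\lambda+O(\lambda^3).$$
Since $\p_\lambda r=Ar>0$, the functions $(s,\theta,r)$ are coordinates on $\Lambda^0$, and $\p_\lambda=Ar\p_r$.

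By \eqref{gauss}, the gradient of $s$ is $-\p_\lambda$ and $\Box_gs=2\p_\lambda A/A$. This gives the transport identity
\begin{equation}\label{transport}
P\big(F(s)Ab\big)=F\,P(Ab)-2F'A^2r\p_rb.
\end{equation}
By \eqref{cometric}, a function $\lambda^k+O(\lambda^{k+2})$ has gradient $k\lambda^{k-1}(\p_\lambda-\p_s)+O(\lambda^k)\mathcal D$, whose divergence is $k(k+1)\lambda^{k-2}+O(\lambda^{k-1})$. The cases $k=-1,0$ read
\begin{equation}\label{boxA}
\Box_gA=O(r^{-2}),\qquad\Box_g(Ar)=O(r^{-1}).
\end{equation}

Short lightlike geodesics are achronal. Hence, for a small interval $I$ around any given time and a small $r_0>0$, the map $\pi$ is a diffeomorphism from $\{s\in I,\ 0<r<2r_0\}=I\times S^2\times(0,2r_0)$ onto its image, and $\phi\circ\pi=s$ there. If this holds for a neighbourhood of $\overline I$, we call $I\times S^2\times(0,r_0)$ a \emph{collar}.

\subsection{Asymmetry}\label{sec_asym}
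Set
$$\Gamma(b,c):=\frac{g(db,dc)}{Ar},\qquad\beta:=\Gamma(r,r).$$
By \eqref{gauss}, $\Gamma(s,c)=-\p_rc$. If $b$ and $c$ are smooth up to $r=0$, then \eqref{cometric} gives
\begin{equation}\label{Gamma}
\begin{gathered}
\Gamma(s+r,c)=-\p_sc+\nabla\alpha\cdot\nabla c+O(r),\qquad r^2\Gamma(b,c)=\nabla b\cdot\nabla c+O(r),\\
\beta=1+2r\alpha+O(r^2).
\end{gathered}
\end{equation}
Let $\cA$ be the smallest real algebra of functions on $\Lambda^0$ that contains $1,s,r$ and is closed under the operations $\Gamma(s,\cdot)$, $\Gamma(r,\cdot)$ and $r^2\Gamma(\cdot,\cdot)$. Its elements are smooth up to $r=0$. The operator
$$\mathcal Sc:=-\Gamma(s+r,c)+\tfrac12r^2\Gamma(\p_r\beta,c)$$
preserves $\cA$, and $\mathcal Sc=\p_sc$ at $r=0$. Consequently
\begin{equation}\label{jets}
\mathcal S^i\p_r^k\beta\in\cA,\qquad\mathcal S^i\p_r^k\beta\,|_{r=0}=\p_s^i\p_r^k\beta\,|_{r=0}.
\end{equation}

\begin{definition}
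The curve $\mu$ is \emph{asymmetric at $s$} if finitely many of the functions $\theta\mapsto\p_s^i\p_r^k\beta(s,\theta,0)$ form an embedding of $S^2$ into a Euclidean space.
\end{definition}

This is an open condition on $s$. We will prove the following statement.

\begin{theorem}\label{general}
Theorem \ref{main} holds under the assumption that each $\mu_j$ is asymmetric on a dense set of times, in place of being twisted.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{freefall}, given Theorem \ref{general}]
Modulo $\dot\mu$, the last three vectors in \eqref{twist} are $a$, $\dot a$ and $\ddot a+|a|^2a$. If the vectors \eqref{twist} are independent, then $a,\dot a,\ddot a$ is a basis of $\R^3$. The functions $\p_s^i\p_r\beta|_{r=0}=2a^{(i)}\cdot\theta$, $i=0,1,2$, then embed $S^2$.

If $\mu$ is a geodesic, the Jacobi equation gives
\begin{gather*}
g(\p_s,\p_s)=-1-\lambda^2g(R(\theta,\dot\mu)\dot\mu,\theta)+O(\lambda^3),\qquad g(\p_s,\vartheta)=O(\lambda^3),\\
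A^{-2}=\lambda^2-\tfrac16\lambda^4\Ric(\ell,\ell)+O(\lambda^5).
\end{gather*}
Hence $g(d\lambda,d\lambda)=-g(\p_s,\p_s)+O(\lambda^4)$ and $Ar=1+\frac18\lambda^2\Ric(\ell,\ell)+O(\lambda^3)$. It follows that
$$\beta=Ar\,g(d\lambda,d\lambda)+O(\lambda^3)=1+r^2\mathcal R+O(r^3).$$
So the hypothesis of Theorem \ref{freefall} also implies asymmetry.
\end{proof}

Let us explain why the hypothesis of Theorem \ref{freefall} is generic. The map $R\mapsto\mathcal R$, from algebraic curvature tensors to the nine-dimensional space of polynomials of degree at most two on $S^2$, is onto. Indeed, it commutes with rotations, and it produces non-zero spherical harmonics of degrees $0$, $1$ and $2$. These come, respectively, from constant curvature, from $\Ric(\dot\mu,e_1)\ne0$, and from a Weyl tensor.

Terms of order $|x'|^2$ added to $g$ in Fermi coordinates change the curvature along $\mu$ arbitrarily and preserve the connection on $\mu$. We can thus add $\epsilon\sum_{k=0}^8(s-s_0)^kp_k(\theta)$ to $\mathcal R$, where the $p_k$ are a basis of these polynomials. The spanning condition at $s_0$ then holds for all small $\epsilon\ne0$. By Baire's theorem, it holds at all rational times for a residual set of those small compactly supported perturbations of $g$ that vanish to second order on $\mu$.

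\subsection{Conjugate points}
For an open interval $I\subset\subset(s^-,s^+)$ and $p\in\D$, let
$$K(I,p):=\{\xi\in\Lambda: s(\xi)\in\overline I,\ \pi(\xi)\le p\}.$$
Every ray leaves the closed set $J^-(p)$ and does not return to it. Hence $K(I,p)$ becomes compact when its limit points on $\{\lambda=0\}$ are added. We say that $(I,p)$ is \emph{admissible} if $K(I,p)\subset\Lambda^0$ and no lightlike geodesic meets $\mu(\overline I)$ twice. The second requirement holds whenever $I$ is short, and both are preserved when $I$ is shrunk. Let
$$B:=\mu((s^-,s^+))\cup\{\pi(\xi):\xi\in\Lambda\text{ is a critical point of }\pi,\ s(\xi)=\phi(\pi(\xi))\}.$$

\begin{lemma}\label{admissible}
Let $x\in\D\setminus B$. Then $(I,p)$ is admissible for some $p\gg x$ and some $I\ni\phi(x)$.
\end{lemma}

\begin{proof}
Suppose not. Let $p\to x$ and shrink $I$ to $\phi(x)$. By compactness we find a critical point $\xi$ with $s(\xi)=\phi(x)$ and $\pi(\xi)\le x$. The ray to $\pi(\xi)$, followed by a causal curve to $x$, joins two points that are not chronologically related. By (C), $\pi(\xi)=x$, so $x\in B$.
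\end{proof}

The next lemma adapts a known property of Riemannian cut loci \cite{AG,IT}.

\begin{lemma}\label{small}
The Hausdorff dimension of $B$ is at most two. In particular, for almost every lightlike vector, the corresponding geodesic does not meet $B$.
\end{lemma}

\begin{proof}
A smooth map sends the set where its rank is at most two to a set of dimension at most two \cite[Theorem 3.4.3]{Fe}. So we only need to consider critical points $\xi$ where $d\pi$ has rank three. At a conjugate point of multiplicity one, $\det d\pi$ has a simple zero along the ray. Near $\xi$ the critical set is therefore a hypersurface $\Sigma$, on which the rank is three. Applying the same theorem to $\pi|_\Sigma$, we may also discard the points where $\pi|_\Sigma$ is not an immersion.

Near each remaining point $\xi$, the range of $d\pi$ along $\Sigma$ equals $d\pi(T\Sigma)$. Hence there is a vector field $Y$ on $\Sigma$ with $d\pi(Y)=d\pi(\p_\lambda)$. By \eqref{gauss}, $Ys=0$. Let $\xi'$ lie slightly before $\xi$ on the integral curve of $Y$. The ray to $\pi(\xi')$, followed by the image of this integral curve, is a causal curve from $\mu(s(\xi))$ to $\pi(\xi)$. It contains the conjugate point $\pi(\xi')$ before its end. By (C), $\mu(s(\xi))\ll\pi(\xi)$, so $\xi$ does not contribute to $B$.

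Finally, the lightlike vectors form a manifold of dimension seven. Those based in $B$ form a set of dimension at most five, and its flowout has dimension at most six.
\end{proof}

\section{Virtual sources}

From now on we treat the two spacetimes as a single system. We put $M=M_1\sqcup M_2$, $\Lambda=\Lambda_1\sqcup\Lambda_2$ and $\delta_\mu=\delta_{\mu_1}+\delta_{\mu_2}$, so that both observers emit the same signal. The functions $s,r,A$, the form $\Gamma$ and the algebra $\cA$ are defined on the disjoint union. Thus an element of $\cA$ is given by the same expression in $s$, $r$ and $\Gamma$ on both components. A collar now means a pair of collars with the same $I$ and $r_0$.

\begin{definition}
An \emph{experiment} consists of admissible pairs $(I,p_1)$ and $(I,p_2)$, a time $s_*\in[\sup I,s^+]$, and real distributions $\psi_j$ compactly supported in $W_j:=\D_j\cap I^-(p_j)$. We require that either both $\psi_j$ are smooth, or $\psi_j=\chi\delta_{\mu_j}$ with $\chi\in C_c^\infty((s_*,s^+))$. We also require that
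\begin{equation}\label{experiment}
\langle\psi_1,U_k(f)\rangle=\langle\psi_2,U_k(f)\rangle,\qquad k\ge1,\quad f\in C_c^\infty((s^-,s_*)).
\end{equation}
\end{definition}

In this section we fix an experiment, and all signals are complex and supported in $(s^-,s_*)$. Let $W=W_1\sqcup W_2$, $v_j=G^*\psi_j$ and $v=G^*(\psi_1-\psi_2)$.

\subsection{Rectification}
Let $N\subset W$ be a neighbourhood of the singular support of $\psi_1-\psi_2$ whose closure misses the arcs $\mu_j([s^-,s_*])$. Consider the reflexive complex Banach spaces
$$X:=L^{8/3}(W)\cap L^4(N),\qquad Z:=L^{4/3}(W)\cap L^2(N).$$
Multiplication maps $X\times X$ to $Z$. Since $W$ is a past set in $\D$, the restriction $Gh|_W$ depends only on $h|_W$. By (S), $G:Z\to X$ is bounded and $G:Z\to L^2(W)$ is compact. By Lemma \ref{forward} and its time reversal, $G(f\delta_\mu)\in X$ and $v\in Z^*$.

By the contraction principle there is $\rho>0$ such that, for $\|y\|_X<\rho$, the equation $u=y-G(u^2)$ has a unique solution $u(y)$ with $\|u(y)\|_X\le2\rho$. It is holomorphic in $y$. We set
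$$Q(y):=\int_Wv\,u(y)^2.$$
For a linear subspace $H\subset Z$, let $\cY_H$ be the space of the waves $G(f\delta_\mu+h)$, where $f$ is a signal and $h\in H$. We call $H$ \emph{silent} if
\begin{equation}\label{silent}
\int_Wvh=0\quad\text{for }h\in H,\qquad Q(y)=0\quad\text{for }y\in\cY_H,\ \|y\|_X<\rho.
\end{equation}
Informally, sources in $H$ do not help the experiment to tell the two spacetimes apart. By analyticity, the second condition holds if for each $y\in\cY_H$ we have $Q(\epsilon y)=0$ for all small $\epsilon$.

The space $\{0\}$ is silent. Indeed, $v$ and $U_k(f)$ have disjoint singular supports, and their supports meet in a compact subset of $W$. Hence \eqref{Uk} and \eqref{experiment} give
$$Q(\epsilon G(f\delta_\mu))=-\sum_{k\ge2}\epsilon^k\int_Wv\,PU_k(f)=-\sum_{k\ge2}\epsilon^k\langle\psi_1-\psi_2,U_k(f)\rangle=0.$$
By Zorn's lemma we can fix a maximal silent subspace $H$, and we write $\cY=\cY_H$. The closure of a silent subspace is silent, so $H$ is closed. Its elements are the virtual sources.

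\begin{lemma}\label{rectify}
Let $y_n\in\cY$ be bounded in $X$. If $y_n\to0$ and $y_n^2\to h_0$ in the sense of distributions, then $h_0\in H$.
\end{lemma}

\begin{proof}
The two sequences converge weakly in $X$ and $Z$, respectively. The quadratic term of $Q(\epsilon y_n)=0$ is $\int vy_n^2=0$, so $\int vh_0=0$.

Let $y\in\cY$, let $\epsilon,\delta\in\mathbb C$ be small, and put $u_n=u(\epsilon y+\delta y_n)$. Then $\int vu_n^2=0$. The sequence
$$u_n-\delta y_n=\epsilon y-G(u_n^2)$$
is precompact in $L^2(W)$. After passing to a subsequence, it converges in $L^2(W)$ to some $u_\infty$. This is also the weak limit of $u_n$, so $\|u_\infty\|_X\le2\rho$. Expanding the square, we find that $u_n^2\to u_\infty^2+\delta^2h_0$ weakly in $Z$. Therefore
$$u_\infty=\epsilon y-\delta^2Gh_0-G(u_\infty^2),\qquad\int vu_\infty^2=0.$$
This says that $Q(\epsilon y-\delta^2Gh_0)=0$. Given $c\in\mathbb C$, the choice $\delta^2=-c\epsilon$ gives $Q(\epsilon(y+cGh_0))=0$ for small $\epsilon$. Thus $H+\mathbb Ch_0$ is silent, and $h_0\in H$ by maximality.
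\end{proof}

Let $K=K(I,p_1)\sqcup K(I,p_2)$. A \emph{weight} is a function $w\in C^\infty(\Lambda^0)$ that vanishes for $s$ outside a compact subset of $I$ and satisfies
$$\|w\|:=\sup_Kr^{1/10}|w|<\infty.$$
For a function $b$ on $\Lambda^0$ supported in $\{s\in I\}$ we put
$$\pi_*b(x):=\sum_{\pi(\xi)=x}b(\xi),\qquad x\in W.$$
By admissibility, the number of terms is bounded. Away from $\mu(\overline I)$ they come from smooth local inverses of $\pi$, so $P\pi_*=\pi_*P$ there. Near $\mu(\overline I)$ there is only one term, and it has small $r$. On $K$ the function $A$ is comparable to $1/r$. Hence
$$\|\pi_*(Aw)\|_X+\|\pi_*(A^2w)\|_Z\le C\|w\|.$$
We define
$$\cW:=\{w\text{ a weight}:\pi_*(A^2w)\in H\}.$$
This space is closed under convergence of weights with respect to $\|\cdot\|$.

\begin{lemma}\label{product}
Let $b^+$ and $b^-$ be weights. Let either $\Phi=s$, or let $b^\pm$ be compactly supported in a collar and $\Phi$ be a smooth real function with $d\Phi\ne0$ on their supports. Suppose that there are $y_\omega^\pm\in\cY$, bounded in $X$, such that
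$$y^\pm_\omega-\pi_*(Ab^\pm e^{\pm i\omega\Phi})\to0\quad\text{in }L^2(W),\qquad\omega\to+\infty.$$
Then $b^+b^-\in\cW$.
\end{lemma}

\begin{proof}
We claim that $y_\omega=y_\omega^++y_\omega^-$ tends to zero and that $y_\omega^2$ tends to $2\pi_*(A^2b^+b^-)$ as distributions. The result then follows from Lemma \ref{rectify}. The leading parts of $y^\pm_\omega$ are dominated by a fixed function in $L^2(W)$, so it is enough to check the claim locally away from $\mu$.

Let $\Phi_m$ be the composition of $\Phi$ with the $m$th local inverse of $\pi$. Apart from the stated limit, all terms oscillate with one of the phases $\pm\Phi_m$, $\pm(\Phi_m+\Phi_{m'})$, or $\Phi_m-\Phi_{m'}$ with $m\ne m'$. We need these phases to have no critical points. In a collar there is only one inverse, so this is clear. If $\Phi=s$, then $-d\Phi_m$ is dual to the velocity of the $m$th ray. These velocities are future pointing. They are distinct, because no lightlike geodesic meets $\mu(\overline I)$ twice. This proves the claim.
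\end{proof}

We call a weight $b$ an \emph{amplitude} if there are $y_\omega\in\cY$, $|\omega|\ge1$, bounded in $X$, such that $y_\omega-\pi_*(Abe^{i\omega s})\to0$ in $L^2(W)$ as $|\omega|\to\infty$. By Lemma \ref{product}, the product of two amplitudes belongs to $\cW$.

\subsection{Radial sources}

\begin{proposition}\label{radial}
Every $F(s)$ with $F\in C_c^\infty(I)$ is an amplitude. Every $w(s,r)$ with $w\in C_c^\infty(I\times(0,\infty))$ belongs to $\cW$.
\end{proposition}

\begin{proof}
We show by induction on $k\ge0$ that $F(s)\log^kr$ is an amplitude for all $F\in C_c^\infty(I)$. Once this is known for $0$ and $k$, multiplication by a cutoff in $s$ shows that $F(s)\log^kr\in\cW$.

Let $b(r)=\log^kr$, extended holomorphically to the right half-plane. Geometric optics fails where $r\lesssim1/|\omega|$, and we correct it by replacing $b$ with
$$b_\omega(r):=\int_0^\infty e^{-\tau}\,b\Big(r+\frac{\tau}{2i\omega}\Big)d\tau.$$
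Integration by parts gives
\begin{equation}\label{ode}
b_\omega'=2i\omega(b_\omega-b).
\end{equation}
For $|\omega|\ge1$ we have $r\le|r+\tau/(2i\omega)|\le r+\tau$. Hence, for bounded $r$ and uniformly in $\omega$,
\begin{equation}\label{bomega}
|b_\omega^{(m)}(r)|\le Cr^{-m-1/10},\qquad m=0,1,2,
\end{equation}
and $b_\omega^{(m)}\to b^{(m)}$ pointwise as $|\omega|\to\infty$. For fixed $\omega$, the function $b_\omega$ is continuous up to $r=0$, and $rb_\omega'\to0$ as $r\to0$ by \eqref{ode}.

Let $z_\omega=Fe^{i\omega s}Ab_\omega$. By \eqref{transport} and the derivative of \eqref{ode}, on $\Lambda^0$ we have
$$Pz_\omega=e^{i\omega s}\big(FA^2r(b_\omega''-2i\omega b_\omega')+R_\omega\big)=e^{i\omega s}\big(-2i\omega FA^2rb'+R_\omega\big),$$
where
$$R_\omega=F\big(b_\omega PA+b_\omega'(\Box_g(Ar)-r\Box_gA)+b_\omega''A^2r(\beta-1)\big)-2F'A^2rb_\omega'.$$
By \eqref{boxA}, \eqref{Gamma} and \eqref{bomega}, $|R_\omega|\le Cr^{-2-1/10}$ on $K$, and $R_\omega$ converges pointwise. By dominated convergence and the Riemann--Lebesgue lemma, $\pi_*(e^{i\omega s}R_\omega)\to0$ weakly in $Z$. Hence $G\pi_*(e^{i\omega s}R_\omega)$ is bounded in $X$ and tends to zero in $L^2(W)$.

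To compute $P\pi_*z_\omega$ across $\mu$, we apply Green's formula on $\{\lambda>\epsilon\}$ and let $\epsilon\to0$. By \eqref{cometric}, the gradient of $\lambda$ is bounded in $M$, $A^{-2}z_\omega\to0$, and $A^{-2}g(dz_\omega,d\lambda)\to-b_\omega(0)Fe^{i\omega s}$. Thus, as distributions in $W$,
$$P\pi_*z_\omega=-4\pi b_\omega(0)Fe^{i\omega s}\delta_\mu-2i\omega\,\pi_*(A^2Fe^{i\omega s}rb')+\pi_*(e^{i\omega s}R_\omega).$$
The first term on the right is a signal, the same for both observers. The second vanishes if $k=0$. If $k\ge1$, it lies in $H$ by the induction hypothesis, since $rb'=k\log^{k-1}r$. As $\pi_*z_\omega$ has past compact support, we conclude that
$$y_\omega:=\pi_*z_\omega-G\pi_*(e^{i\omega s}R_\omega)\in\cY.$$
By \eqref{bomega} and dominated convergence, this family shows that $Fb$ is an amplitude. The induction is complete.

The map $\zeta\mapsto\pi_*(A^2Fr^\zeta)\in Z$ is holomorphic for $\operatorname{Re}\zeta>-1/10$, and all its derivatives at $0$ lie in the closed subspace $H$. Hence all its values lie in $H$, in particular those with $\zeta$ imaginary. Fourier inversion in $\log r$ gives $F(s)c(r)\in\cW$ for $c\in C_c^\infty((0,\infty))$. Sums of such products approximate $w(s,r)$.
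\end{proof}

\subsection{Sources depending on the direction}

\begin{proposition}\label{angular}
Suppose that $\mathcal C=\{s\in I,\ 0<r<r_0\}$ is a collar, and let $b_1,\dots,b_n\in\cA$. Then every smooth function of $(s,r,b_1,\dots,b_n)$ that is compactly supported in $\mathcal C$ belongs to $\cW$.
\end{proposition}

\begin{proof}
Let $\bb=(s,r,\dots)$ be a finite tuple of smooth real functions on $\mathcal C$. We call it \emph{available} if every smooth function of $\bb$ that is compactly supported in $\mathcal C$ lies in $\cW$. The tuple $(s,r)$ is available by Proposition \ref{radial}. We say that a function can be \emph{adjoined} to an available tuple if it is a smooth function of some longer available tuple. By the definition of $\cA$, it suffices to prove the following: if $\bb$ is available and $c,c'\in\cA$ are smooth functions of $\bb$, then $\Gamma(c,c')$ can be adjoined. Below, $w$ denotes an arbitrary compactly supported smooth function of $\bb$.

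We begin with two observations. First, let $\Phi$ be a smooth real function of $\bb$ such that $\Gamma(\Phi,\Phi)\ne0$ on $\{(s,r)\in S\}$, where $S\subset I\times(0,r_0)$ is a compact neighbourhood of the projection of $\supp w$. Then
\begin{equation}\label{offshell}
w\,\Gamma(\Phi,\Phi)^{-2}\in\cW.
\end{equation}
Indeed, $we^{i\omega\Phi}\in\cW$, so $y_\omega=-\omega^2G\pi_*(A^2we^{i\omega\Phi})\in\cY$. Since the phase is not characteristic, we can solve
$$P\big(e^{i\omega\Phi}(z_0+\omega^{-1}z_1+\omega^{-2}z_2)\big)=-\omega^2A^2we^{i\omega\Phi}+O(\omega^{-1})$$
algebraically, with smooth $z_m$ supported in $\supp w$ and $z_0=Aw/(r\Gamma(\Phi,\Phi))$. Thus $y_\omega=\pi_*(z_0e^{i\omega\Phi})+O(\omega^{-1})$ in $X$. We repeat this with $-\omega$ in place of $\omega$ and $r^2\chi(s,r)$ in place of $w$, where $\chi$ is supported in $S$ and equals one on $\supp w$. Lemma \ref{product} then gives \eqref{offshell}.

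Second, let $e$ be a smooth real function on $\mathcal C$. Suppose that, for each $w$,
\begin{equation}\label{adjoin}
w(\tau+e)^{-2}\in\cW\quad\text{for all large }\tau.
\end{equation}
Expanding in powers of $1/\tau$, we get $we^k\in\cW$ for all $k$. By the Weierstrass theorem, $(\bb,e)$ is available.

Now take $\Phi=\tau s+\sigma r+c$. Since $\Gamma(s,\cdot)=-\p_r$,
$$\Gamma(\Phi,\Phi)=-2\tau(\sigma+\p_rc)+\Gamma(\sigma r+c,\sigma r+c).$$
Let $\sigma>\sup_{\mathcal C}|\p_rc|$. Then \eqref{offshell} applies for large $\tau$. Multiplying it by $\tau^2$ and letting $\tau\to\infty$, we obtain $w(\sigma+\p_rc)^{-2}\in\cW$. By \eqref{adjoin} we may adjoin $\p_rc$, and we do so.

We can now replace $w$ by $4(\sigma+\p_rc)^2w$ in \eqref{offshell}. This gives \eqref{adjoin} with
$$e=-\frac{\Gamma(\sigma r+c,\sigma r+c)}{2(\sigma+\p_rc)}.$$
Hence $\Gamma(\sigma r+c,\sigma r+c)$ can be adjoined. It is quadratic in $\sigma$, so three values of $\sigma$ give $\Gamma(c,c)$. Polarization gives $\Gamma(c,c')$.
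\end{proof}

\section{Recovery near the observer}

In this section and the next we assume the hypotheses of Theorem \ref{general}. Let $\cT\subset(s^-,s^+)$ be the open dense set of times at which both curves are asymmetric. We first identify the directions seen by the two observers.

\begin{lemma}\label{angles}
Let $s_0\in\cT$. There are an interval $I(s_0)\ni s_0$, a number $r_0>0$ and a smooth family $\Theta_s\in O(3)$ with the following properties, once $\pi_2(s,\theta,\lambda)$ is replaced by $\pi_2(s,\Theta_s\theta,\lambda)$. In the coordinates $(s,\theta,r)$ on the collars $I(s_0)\times S^2\times(0,r_0)$, the metrics $\pi_1^*g_1$ and $\pi_2^*g_2$ are conformal, and some tuple of elements of $\cA$ restricts to one and the same embedding on both collars.
\end{lemma}

\begin{proof}
By \eqref{jets} and asymmetry, there are a tuple $\bb^0=(s,r,\dots)$ in $\cA$ and a collar $\mathcal C_1\sqcup\mathcal C_2$ around $s_0$ such that $\bb^0$ embeds the closure of each $\mathcal C_j$. Let $\bb$ consist of $\bb^0$ and of the functions $r^2\Gamma(c,c')$, where $c$ and $c'$ are components of $\bb^0$. Choose $s_1<s_0<s_2$ close to $s_0$ and put $p_j=\mu_j(s_2)$. We may assume that all rays from $\mu_j([s_1,s_2])$ leave $J^-(p_j)$ before they leave $\mathcal C_j$. Set
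$$O_j:=\{\xi\in\mathcal C_j:s(\xi)>s_1,\ \pi_j(\xi)\ll p_j\}.$$

We claim that $\bb(O_1)=\bb(O_2)$. Suppose that $\xi\in O_1$ and $\bb(\xi)\notin\bb(O_2)$. Let $y=\pi_1(\xi)$, and let $s'$ be the first time at which $y\le\mu_1(s')$. Choose
$$s(\xi)<s_*<s'<s''<s_2,\qquad I=(s_1,s_*).$$
By \eqref{data}, every real $\chi\in C_c^\infty((s_*,s''))$ defines an experiment with $\psi_j=\chi\delta_{\mu_j}$. Proposition \ref{angular} and \eqref{silent} give
\begin{equation}\label{moments}
\int_{\mathcal C_1}(v_1\circ\pi_1)\,w(\bb)\,ds\,d\theta\,d\lambda=\int_{\mathcal C_2}(v_2\circ\pi_2)\,w(\bb)\,ds\,d\theta\,d\lambda
\end{equation}
for all smooth $w$ supported near $\bb(\xi)$.

We have $\supp v_2\subset J^-(\mu_2(s''))$. By compactness, the right-hand side of \eqref{moments} vanishes for all $w$ supported in some neighbourhood of $\bb(\xi)$ that does not depend on $\chi$. Since $\bb$ embeds $\mathcal C_1$, it follows that $v_1=0$ in a fixed neighbourhood of $y$. Letting $\chi\to\delta_{s'}$, we find that $G^*\delta_{\mu_1(s')}$ vanishes near $y$. But $y$ lies on a past lightlike geodesic from $\mu_1(s')$ by (C), and this contradicts (W). The claim follows by symmetry.

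Thus $\kappa:=(\bb|_{O_2})^{-1}\circ\bb|_{O_1}$ is a diffeomorphism that preserves $s$ and $r$. It also preserves $\Gamma$, because the differentials of the components of $\bb^0$ span the cotangent spaces. In particular $\kappa$ is conformal and preserves $\p_r=-\Gamma(s,\cdot)$. Each ray meets $O_j$ in an initial segment, so $\kappa(s,\theta,r)=(s,\Theta_s(\theta),r)$ for a smooth family of diffeomorphisms $\Theta_s$ of $S^2$. By \eqref{Gamma}, $r^2\Gamma$ tends to the dual of the round metric as $r\to0$. Hence $\Theta_s\in O(3)$. It remains to choose $I(s_0)$ and $r_0$ so that the corresponding collars lie in $O_1$ and $O_2$.
\end{proof}

For each $s_0\in\cT$ we fix these choices once and for all. Over $I(s_0)$ we regard $\Lambda_1^0$ and $\Lambda_2^0$ as open subsets of $I(s_0)\times S^2\times(0,\infty)$ by means of $(s,\theta,r)$. A function of $(s,\theta,r)$ is then a function on both components. The relabelling by $\Theta_s$ does not change $d\theta$ or $A_2$.

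\begin{proposition}\label{all}
For every experiment with $I\subset I(s_0)$, we have $C_c^\infty(I\times S^2\times(0,\infty))\subset\cW$.
\end{proposition}

\begin{proof}
For functions supported in $\{r<r_0\}$ this follows from Lemma \ref{angles} and Proposition \ref{angular}. We carry it outwards along the rays. Choose $h_0\in C_c^\infty((0,r_0/3))$ with $\int h_0\,dr/r=1$, and let $h_{k+1}(r)=\int_0^rh_k(r')\,dr'/r'$.

We claim that $c(s,\theta)h_k(r)\in\cW$ for all $k$ and all $c\in C_c^\infty(I\times S^2)$. This holds for $k=0$. Assume it for $k$, and let $b=ch_{k+1}$, which vanishes for small $r$. By \eqref{transport},
$$P\pi_*(Abe^{i\omega s})=-2i\omega\,\pi_*(A^2e^{i\omega s}ch_k)+\pi_*(e^{i\omega s}P(Ab)).$$
The first term on the right lies in $H$, and the second tends weakly to zero in $Z$. As in the proof of Proposition \ref{radial}, $b$ is an amplitude. Multiplying by an amplitude $F(s)$ equal to one on $\supp b$, we get $b\in\cW$.

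For $r\ge r_0/3$ and $k\ge1$, $h_k$ is a polynomial in $\log r$ of degree exactly $k-1$. Let $\chi(r)$ be smooth, equal to zero for $r<r_0/3$ and to one for $r>r_0/2$. Subtracting functions supported in the collar, we obtain $c(s,\theta)\chi(r)\log^kr\in\cW$ for all $k\ge0$. Since $\log r$ is bounded on $K\cap\supp\chi$, the Weierstrass theorem completes the proof.
\end{proof}

\begin{proposition}\label{transfer}
Consider an experiment with $I\subset I(s_0)$. Then
\begin{equation}\label{vv}
\frac{v_1\circ\pi_1}{A_1}=\frac{v_2\circ\pi_2}{A_2}\qquad\text{on }I\times S^2\times(0,\infty),
\end{equation}
where each side is extended by zero outside $\Lambda_j^0$.

Suppose further that $\xi\in\Lambda_1^0\cap\Lambda_2^0$ satisfies $s(\xi)\in I$, $v_1(\pi_1(\xi))\ne0$ and $\pi_j(\xi)\notin\supp\psi_j$, and that $\pi_1^*g_1$ and $\pi_2^*g_2$ are conformal near $\xi$. Let $\Xi=\pi_2\circ\pi_1^{-1}$, where $\pi_1$ is inverted near $\xi$. Then, in some neighbourhood of $\pi_1(\xi)$, the map $\Xi$ is an isometry, $q_1=\Xi^*q_2$, and $U_k(f)=\Xi^*U_k(f)$ for all $k$ and all $f\in C_c^\infty((s^-,s_*))$.
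\end{proposition}

\begin{proof}
Fix $f$ and let $u=u(\epsilon G(f\delta_\mu))=\sum_k\epsilon^kU_k(f)$. For small $\epsilon$, the operator $1+2uG$ is invertible on $Z$. Define $v^\epsilon\in Z^*$ by
$$\int v^\epsilon h=\int v\,(1+2uG)^{-1}h,\qquad h\in Z.$$
It is holomorphic in $\epsilon$, and $v^0=v$. Taking $h=(P+2u)\varphi$ with $\varphi\in C_c^\infty(W)$, we get
\begin{equation}\label{adjoint}
(P+2u)v^\epsilon=\psi_1-\psi_2.
\end{equation}
Let $h\in H$, and put $\sigma_\delta=\delta h-u(G(\epsilon f\delta_\mu+\delta h))^2$. By \eqref{silent}, $\int v\sigma_\delta=0$ for small $\delta$. The derivative $\dot\sigma$ at $\delta=0$ satisfies $\dot\sigma=h-2uG\dot\sigma$. Hence $\int v^\epsilon h=0$.

Write $v^\epsilon=v_1^\epsilon$ on $W_1$ and $v^\epsilon=-v_2^\epsilon$ on $W_2$, extended by zero to $\D_j$. We take $h=\pi_*(A^2w)$ with $w$ as in Proposition \ref{all}. Since $A^2$ times the volume is $ds\,d\theta\,dr/(Ar)$, we obtain \eqref{vv} almost everywhere, with $v_j^\epsilon$ in place of $v_j$. For $\epsilon=0$ both sides are smooth, because $v_j\circ\pi_j$ is supported in $K(I,p_j)$. This proves the first claim.

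Now let $\pi_2^*g_2=c^2\pi_1^*g_1$ near $\xi$, with $c>0$. The identity $g(ds,dr)=-Ar$ gives $A_2=c^{-2}A_1$. On the other hand, $A^{-2}d\theta$ is the area element of the surfaces where $s$ and $r$ are constant, so $A_2=c^{-1}A_1$. Therefore $c=1$ and $A_1=A_2$.

It follows that $\Xi$ is an isometry and $v_1^\epsilon=\Xi^*v_2^\epsilon$. Subtracting the two equations \eqref{adjoint}, we find
$$\Big(q_1-\Xi^*q_2+2\sum_{k\ge1}\epsilon^k\big(U_k(f)-\Xi^*U_k(f)\big)\Big)v_1^\epsilon=0$$
in a neighbourhood of $\pi_1(\xi)$. We may choose this neighbourhood independently of $f$ and so that $v_1\ne0$ in it. Comparing powers of $\epsilon$ completes the proof.
\end{proof}

\begin{definition}
An isometry $\Psi$ from an open subset of $\D_1$ onto an open subset of $\D_2$ is \emph{matching} if $q_1=\Psi^*q_2$ and $U_k(f)=\Psi^*U_k(f)$ almost everywhere, for all $k\ge1$ and all $f\in C_c^\infty((s^-,s^+))$.
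\end{definition}

\begin{corollary}\label{start}
Let $s_0\in\cT$. Every neighbourhood of $\mu_1(s_0)$ contains the non-empty domain of a matching isometry.
\end{corollary}

\begin{proof}
Take $\xi=(s_0,\theta,r)$ with $r$ small, and let $s'$ be the first time at which $\pi_1(\xi)\le\mu_1(s')$. Consider the experiments in the proof of Lemma \ref{angles}, with $I\subset I(s_0)$. By (W) we can choose $\chi$ so that $v_1\circ\pi_1\ne0$ at some point $\xi'$ as close to $\xi$ as we wish. By Lemma \ref{angles}, Proposition \ref{transfer} applies at $\xi'$. Near $\pi_j(\xi')$ the retarded time is less than $s_*$. By causality, any signal can therefore be cut off before $s_*$ without changing $U_k(f)$ there. Hence $\Xi$ is matching near $\pi_1(\xi')$.
\end{proof}

\section{Continuation to the causal diamond}

Let $\Psi$ be a matching isometry. Letting $f\to\delta_s$ in $U_1(f)=\Psi^*U_1(f)$, we see that $G\delta_{\mu_1(s)}=\Psi^*G\delta_{\mu_2(s)}$. By (C) and (W), $\phi(x)$ is the largest $s$ such that $x\in\supp G\delta_{\mu(s)}$. Hence
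\begin{equation}\label{phiphi}
\phi_1=\phi_2\circ\Psi.
\end{equation}
In particular, $\Psi$ preserves the time orientation.

Let $\mathcal E$ be the open dense set of points $y\in\D_1$ that are not on $\mu_1$ and satisfy $\phi_1(y)\in\cT$. For each $y\in\mathcal E$ we fix $\xi_y\in\Lambda_1$ with $\pi_1(\xi_y)=y$ and $s(\xi_y)=\phi_1(y)$. Such a point exists by (C). The next lemma uses the domain of a matching isometry as a set of detectors.

\begin{lemma}\label{step}
Let $(I,p_1)$ and $(I,p_2)$ be admissible. Let $\Psi$ be a matching isometry with domain $O\subset I^-(p_1)$ and range in $I^-(p_2)$. Suppose that $y\in\mathcal E$, that $\phi_1(y)\in I$, and that a future pointing lightlike geodesic from $y$ meets $O$. Then there is a matching isometry $\Xi$, defined near $y$, such that
\begin{equation}\label{GG}
G\delta_y=\Psi^*G\delta_{\Xi(y)}\quad\text{in }O.
\end{equation}
The point $\Xi(y)$ depends only on $y$.
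\end{lemma}

\begin{proof}
Let $s_0=\phi_1(y)$, and shrink $I$ so that $s_0\in I\subset I(s_0)$. Since $y\ll p_1$, we have $\xi_y\in\Lambda_1^0$. Let $z\in O$, $z\ne y$, lie on the given geodesic. Every real $\psi_1\in C_c^\infty(O)$ defines an experiment with $\psi_2=\psi_1\circ\Psi^{-1}$ and $s_*=s^+$, and $v_j(x)=\langle G\delta_x,\psi_j\rangle$. By (W), $v_1(y)\ne0$ for suitable $\psi_1$ supported arbitrarily close to $z$. Then \eqref{vv} shows that $\xi_y\in\Lambda_2^0$.

Thus the local diffeomorphism $\Xi=\pi_2\circ\pi_1^{-1}$ is defined near $y$, and $\Xi(y)=\pi_2(\xi_y)$ depends only on $y$. As $\psi_1$ is arbitrary, \eqref{vv} gives
\begin{equation}\label{GcG}
G\delta_x=\frac{A_1}{A_2}(\pi_1^{-1}(x))\,\Psi^*G\delta_{\Xi(x)}\quad\text{in }O,\qquad x\text{ near }y.
\end{equation}

Let $\gamma$ be any lightlike geodesic close to the given one. Let $\hat\gamma$ be the lightlike geodesic in $\D_2$ that extends the image under $\Psi$ of the part of $\gamma$ near $z$. Comparing wave front sets in \eqref{GcG} by (W), we see that $\Xi$ maps the part of $\gamma$ near $y$ into $\hat\gamma$. Hence, at every point near $y$, the quadratic form $\Xi^*g_2$ vanishes on an open subset of the light cone of $g_1$. The cone is an irreducible quadric, so $\Xi$ is conformal.

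Moreover, $\Xi(y)\ne\Psi(z)$, because the wave front set of $G\delta_y$ over $z$ contains only lightlike covectors. We can therefore choose $\psi_1$ so that all hypotheses of Proposition \ref{transfer} hold at $\xi_y$. It follows that $\Xi$ is matching and $A_1=A_2$ near $\xi_y$, which turns \eqref{GcG} into \eqref{GG}.
\end{proof}

\begin{lemma}\label{unique}
Any two matching isometries agree on the intersection of their domains, and so do their inverses.
\end{lemma}

\begin{proof}
Let $\Psi$ and $\Psi'$ be matching. By Lemma \ref{small}, the points $y\in\mathcal E\setminus B_1$ with $\Psi(y),\Psi'(y)\notin B_2$ are dense in the common domain. For such $y$, Lemma \ref{admissible} and \eqref{phiphi} allow us to apply Lemma \ref{step} to $\Psi$, with $O$ a small neighbourhood of $y$. Applying $P$ to \eqref{GG} gives $\delta_y=\Psi^*\delta_{\Xi(y)}$, so $\Psi(y)=\Xi(y)$. In the same way $\Psi'(y)=\Xi(y)$. By continuity $\Psi=\Psi'$ on the common domain. For the inverses, we exchange the roles of the two spacetimes.
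\end{proof}

By Lemma \ref{unique}, the union of all matching isometries is a matching isometry $\Psi:\Omega\to\D_2$. We must show that $\Omega=\D_1$. The following consequence of maximality will be used twice.

\begin{itemize}
\item[(E)] Suppose that a smooth map from a neighbourhood of $x\in\D_1$ to $\D_2$ agrees with $\Psi$ on a dense open subset of that neighbourhood. Then $x\in\Omega$.
\end{itemize}

Indeed, by continuity the map is a local isometry that preserves the potentials. It preserves the functions $U_k(f)$ because they are continuous off the curves $\mu_j$.

For a past pointing lightlike vector $\zeta$, let $\gamma_\zeta(t)$, $t\ge0$, be the maximal geodesic in $\D_j$ with initial velocity $\zeta$. If $\zeta$ is based in $\Omega$, we write $\hat\zeta=d\Psi(\zeta)$. We call such a vector \emph{regular} if $\gamma_\zeta$ misses $B_1$ and $\gamma_{\hat\zeta}$ misses $B_2$. By Lemma \ref{small}, regular vectors are dense.

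\begin{lemma}\label{regular}
If $\zeta$ is regular, then $\gamma_\zeta$ stays in $\Omega$.
\end{lemma}

\begin{proof}
Suppose that $x_1=\gamma_\zeta(t_0)$ is the first point outside $\Omega$. For $t<t_0$ we have $\Psi(\gamma_\zeta(t))=\gamma_{\hat\zeta}(t)$. By \eqref{phiphi}, these points lie in the compact set $J^+(\mu_2(\phi_1(x_1)))\cap J^-(\gamma_{\hat\zeta}(0))$. Hence $x_2=\gamma_{\hat\zeta}(t_0)$ is defined, and $\phi_2(x_2)=\phi_1(x_1)$. Since $x_j\notin B_j$, there are admissible pairs $(I,p_j)$ with $x_j\ll p_j$ and $\phi_1(x_1)\in I$. Moving the base point $z$ of $\zeta$ along $\gamma_\zeta$, we may assume that $z\ll p_1$ and $\Psi(z)\ll p_2$.

Apply Lemma \ref{step} with $O$ a small neighbourhood of $z$. It shows that every $y\in\mathcal E$ near $x_1$ belongs to $\Omega$. If $y=\gamma_\eta(t_0)$ with $\eta$ near $\zeta$, then \eqref{GG} and (W) show in addition that
$$\Psi(y)=\gamma_{\hat\eta}(t(\eta))$$
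for some $t(\eta)>0$. The function $\phi_2$ is non-increasing along $\gamma_{\hat\eta}$. It is strictly decreasing along $\gamma_{\hat\zeta}$, which misses $\mu_2$. As $\eta\to\zeta$ we have $\phi_2(\Psi(y))=\phi_1(y)\to\phi_2(x_2)$, and therefore $t(\eta)\to t_0$.

Choose two smooth families $\eta_1(y),\eta_2(y)$ of lightlike vectors, defined for $y$ near $x_1$, such that $\gamma_{\eta_i(y)}(t_0)=y$. We arrange that $\eta_1(x_1)=\zeta$, and that $\eta_2(x_1)$ is close to $\zeta$ but generates a different geodesic. For $y\in\mathcal E$ near $x_1$, the numbers $t_i(y)=t(\eta_i(y))$ satisfy
\begin{equation}\label{cross}
\gamma_{\hat\eta_1(y)}(t_1(y))=\gamma_{\hat\eta_2(y)}(t_2(y))=\Psi(y).
\end{equation}
As $y\to x_1$, we have $t_1(y)\to t_0$ and $\Psi(y)\to x_2$. The numbers $t_2(y)$ stay close to $t_0$, so they converge to the unique parameter at which $\gamma_{\hat\eta_2(x_1)}$ passes through $x_2$.

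The two limiting geodesics are different near $\Psi(z)$, so their velocities at $x_2$ are linearly independent. The implicit function theorem, applied to two suitable components of the first equation in \eqref{cross}, shows that $t_1(y)$ and $t_2(y)$ are restrictions of smooth functions defined near $x_1$. Thus $\Psi|_{\mathcal E}$ extends smoothly to a neighbourhood of $x_1$. By (E), $x_1\in\Omega$, which is a contradiction.
\end{proof}

We now remove the regularity assumption.

\begin{lemma}\label{every}
For every past pointing lightlike vector $\zeta$ based in $\Omega$, the geodesic $\gamma_\zeta$ stays in $\Omega$.
\end{lemma}

\begin{proof}
After rescaling $\zeta$, it suffices to consider the point $x=\gamma_\zeta(1)$. The set of lightlike vectors $\eta$ with $\gamma_\eta([0,1])\subset\Omega$ is open, and it is dense near $\zeta$ by Lemma \ref{regular}. For these $\eta$ we have $\Psi\circ\gamma_\eta=\gamma_{\hat\eta}$ on $[0,1]$. By \eqref{phiphi}, these curves lie in a fixed compact subset of $\D_2$. Hence $\gamma_{\hat\zeta}$ cannot leave this set before time $1$, and it is defined on $[0,1]$.

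The maps $F_1(\eta)=\gamma_\eta(1)$ and $F_2(\eta)=\gamma_{\hat\eta}(1)$ are thus smooth near $\zeta$, and $F_1$ is a submersion. On a dense open set $F_2=\Psi\circ F_1$, so $dF_2$ vanishes on $\ker dF_1$ everywhere near $\zeta$. Therefore $F_2=\Xi\circ F_1$ near $\zeta$, where $\Xi$ is smooth near $x$ and agrees with $\Psi$ on a dense open set. By (E), $x\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $x\in\D_1$, and choose $s_0\in\cT$ with $x\ll\mu_1(s_0)$. By Corollary \ref{start}, there is $z\in\Omega$ with $x\ll z$. Covering a timelike curve by convex neighbourhoods, we can join $z$ to $x$ by a past pointing broken lightlike geodesic, which lies in $\D_1$. By Lemma \ref{every}, $x\in\Omega$. Thus $\Omega=\D_1$, and by symmetry $\Psi(\Omega)=\D_2$.

Finally, the singular support of $U_1(f)$ in $\D_j$ is exactly $\mu_j(\supp f)$. Since $\Psi$ is matching, it follows that $\Psi\circ\mu_1=\mu_2$.
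\end{proof}

\section{Necessity of a condition on the curve}

\begin{proof}[Proof of Proposition \ref{counter}]
(1) We may assume that $\mu$ lies in the plane $x_1=x_2=0$. Let $(\varrho,\varphi)$ be polar coordinates in the variables $(x_1,x_2)$. Let $\eta$ be a small one-form in the variables $(t,x_3,\varrho)$, compactly supported in $\{\varrho>0\}$. The metric
$$g_\eta=-dt^2+dx_3^2+d\varrho^2+\varrho^2(d\varphi+\eta)^2$$
is globally hyperbolic and equals the Minkowski metric $g_0$ near $\mu$. On functions that do not depend on $\varphi$, we have $\Box_{g_\eta}=\Box_{g_0}$. The functions $U_k(f)$ do not depend on $\varphi$, so they are the same for both metrics, and so is $L$. The scalar curvature of $g_\eta$ is $-\frac14\varrho^2(d\eta)_{ik}(d\eta)^{ik}$. For suitable $\eta$ it does not vanish identically in $\D$.

(2) Let $M_\pm$ be the quotient of Minkowski space by the group generated by
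$$(t,x_1,x_2,x_3)\mapsto(t,x_1+1,x_2,\pm x_3).$$
Let $\mu_\pm$ be the projection of a uniform circular motion in the hyperplane $x_3=0$. The first three vectors in \eqref{twist} are then independent everywhere, and the two curves have the same lifts to Minkowski space.

The functions $U_k(f)$ on $M_+$ are even in $x_3$. Their lifts are therefore invariant under both groups, and they descend to the solutions of \eqref{Uk} on $M_-$. Hence $L_+=L_-$. The diamond $\D_+$ is orientable. If $s^+-s^-$ is large, then $\D_-$ contains a closed line in the $x_1$ direction lying in $\{x_3=0\}$. This loop reverses orientation, so $\D_-$ is not orientable.
\end{proof}

\end{document}
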